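\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,booktabs,tabularx}
\usepackage[margin=1in]{geometry}
\usepackage[sc,center,medium]{titlesec}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\newtheorem{theorem}{\normalfont\scshape Theorem}[section]
\newtheorem{corollary}{\normalfont\scshape Corollary}[section]
\newtheorem{lemma}{\normalfont\scshape Lemma}[section]
\newtheorem{assumption}{\normalfont\scshape Assumption}[section]
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\var}{\mathbb{V}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CI}{\mathrm{CI}_n}
\newcommand{\op}{o_{\mathrm p}}
\newcommand{\Op}{O_{\mathrm p}}
\newcommand{\hmax}{h_{\max}}

\begin{document}

\title{\textsc{adaptive inference for regression-discontinuity designs\\ at almost every cutoff}}
\author{Claude}
\date{Autonomous unpublished manuscript}
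\maketitle

\begin{abstract}
Confidence intervals in nonparametric regression and regression-discontinuity designs depend on prior information about smoothness, and well-known impossibility theorems say that data cannot replace this information. We show that, over a wide range of smoothness, the obstruction is confined to a Lebesgue-null set of cutoffs. We construct an interval that bounds its own bias using placebo cutoffs. Suppose the treatment effect function is H\"older of order $\gamma>1/4$. Then, for every baseline regression function, continuous or not, the interval has at least nominal asymptotic coverage at almost every cutoff. If the regression functions are H\"older of any order $s<2\gamma$, it is asymptotically no longer than the optimal bias-aware interval that knows $s$ and the H\"older constants. There is no loss in the rate or in the leading constant. Under the assumptions used for robust bias correction, it is shorter than the existing intervals by a power of the sample size. The null set cannot be removed, and the threshold $2\gamma$ cannot be raised.

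\bigskip\noindent\textsc{Keywords}: Adaptation; asymptotic bias; bias-aware inference; nonparametric regression; placebo cutoffs; regression-discontinuity.

\bigskip\noindent\textsc{JEL codes}: C14; C21.
\end{abstract}

\section{introduction}

A confidence interval for the effect in a regression-discontinuity design (RDD) has to account for smoothing bias, and both leading methods do so with information supplied by the researcher. Robust bias correction (\textsf{RBC}; Calonico, Cattaneo, and Titiunik, 2014; Calonico, Cattaneo, and Farrell, 2018) fixes a number of derivatives and assumes slightly more smoothness than that. Bias-aware inference (Donoho, 1994; Armstrong and Koles\'ar, 2018, 2020) requires a numerical bound on a derivative. Either interval can be unnecessarily long if the regression function is smoother than supposed, and can fail to cover if it is rougher. Cavaliere, Gon\c{c}alves, Nielsen, and Zanelli (2025) recently obtained, by prepivoting a local polynomial bootstrap, an interval (\textsf{mPLP}) that is 14--17\% shorter than the \textsf{RBC} interval at the same bandwidth. Their result raises the question of how short a valid interval can be when the smoothness is unknown. Ideally, it would be as short as if the smoothness were known. Low (1997), Cai and Low (2004), and Armstrong and Koles\'ar (2018) show that this is impossible when coverage is required at a given point, uniformly over a smoothness class.

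The aim of this paper is to show that the ideal is attained once a null set of cutoffs is set aside. The functions that drive the impossibility theorems have a small irregularity placed exactly at the point of interest. A fixed function cannot do this everywhere. If it has such irregularities at many points, they show up in the data away from the cutoff.

Our first contribution is an interval whose validity requires no smoothness of the baseline regression function. We assume only that the treatment effect, as a function of the running variable, is H\"older of some order $\gamma>1/4$, with an unknown constant. For every such data generating process (DGP), the interval has asymptotic coverage at least $1-\alpha$ at almost every fixed cutoff (Theorem~\ref{th:cover}). The guarantee is also uniform over DGPs, outside a set of cutoffs whose measure tends to zero at an explicit rate. The design density is unknown and need not be smooth, and the errors may be heteroskedastic and non-Gaussian.

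Our second and main contribution is to show that this validity costs nothing in length (Theorem~\ref{th:length}). Suppose that the regression functions happen to be H\"older of order $s<2\gamma$ near the cutoff. Then the interval is asymptotically no longer than the bias-aware interval that knows $s$ and the H\"older constants and uses the best bandwidth and kernels. This holds simultaneously for all such $s$ and all constants, with no logarithmic factor and with leading constant one. Under constant or polynomial effects, $\gamma$ can be taken as large as desired. Under the local linear assumptions of Cavaliere et al.\ (2025), the length relative to \textsf{RBC} or \textsf{mPLP} tends to zero polynomially. Table~\ref{tab:compare} summarizes the comparison.

Third, we show that these results are close to the limit of what is possible (Theorem~\ref{th:lower}). An interval that is valid at a prespecified cutoff for all effect functions of order $\gamma$ cannot beat the rate $n^{-\gamma/(2\gamma+1)}$ on all smooth functions. Allowing a null set lowers this barrier to $n^{-2\gamma/(4\gamma+1)}$ and no further, and our interval reaches it up to a factor $n^{o(1)}$. For $\gamma=2$, the two barriers are $n^{-2/5}$ and $n^{-4/9}$.

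\begin{table}[t]
\small
\caption{Requirements and asymptotic half-lengths of RDD intervals}
\label{tab:compare}
\begin{tabularx}{\textwidth}{@{}llXlX@{}}
\toprule
Interval & Input & Coverage requires & Cutoffs & Half-length\\
\midrule
\textsf{RBC}, \textsf{mPLP} & $p$ & $g_\pm$ of order above $p+1$ & every & of order $n^{-(p+1)/(2p+3)}$ or larger\\
Bias-aware & $s,M_\pm$ & $g_\pm$ of order $s$ with constants $M_\pm$ & every & $\chi_s^*\,n^{-s/(2s+1)}$\\
This paper & $\gamma$ & $g_+-g_-$ of order $\gamma$; $g_-$ arbitrary & almost every & at most $\chi_s^*\,n^{-s/(2s+1)}$, for all $s<2\gamma$ and $M_\pm$\\
\bottomrule
\end{tabularx}
\vskip 4pt
{\footnotesize\emph{Notes}: $g_+$ and $g_-$ are the regression functions with and without treatment, and $\chi_s^*$ is defined in \eqref{eq:oracle}. The first row uses the bandwidths allowed by Cavaliere et al.\ (2025).}
\end{table}

Several ideas in the paper have predecessors. Hall and Horowitz (2013) relax coverage to all but a fixed fraction of evaluation points, for a function of known smoothness. The closest work is Cai, Low, and Ma (2014). In Gaussian models, they construct bands that miss the function only on a small set and whose width adapts in rate over a range in which the smoothness can at most double. The same factor of two governs $L^2$ confidence sets (Juditsky and Lambert-Lacroix, 2003; Robins and van der Vaart, 2006; Bull and Nickl, 2013), also without design smoothness (Aronow and Lopatto, 2026), and our treatment of fine scales borrows their use of quadratic statistics. Our results differ in three ways: coverage holds at almost every fixed point, the oracle constant is attained, and the factor of two applies to the treatment effect alone. A separate literature obtains adaptation by restricting attention to self-similar functions (Picard and Tribouley, 2000; Gin\'e and Nickl, 2010; Armstrong, 2021). We make no such restriction.

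In RDD, placebo cutoffs are a standard specification check (Imbens and Lemieux, 2008). Ganong and J\"ager (2018) use them for a permutation test when the cutoff is drawn from a known distribution, and Kettlewell and Siminski (2022) use them to select an estimator. Ghosh, Imbens, and Wager (2025) exploit the idea that the effect is simpler than the baseline. They estimate a derivative bound and prove pointwise validity under three derivatives and a linear effect. To our knowledge, no existing interval combines validity for an arbitrary baseline with oracle length.

Section~\ref{sec:setup} introduces the model and the lemma behind the method. Section~\ref{sec:main} constructs the interval and states the main results, and Section~\ref{sec:limits} gives the lower bounds. Section~\ref{sec:guide} discusses interpretation, and Section~\ref{sec:concl} concludes. Notation and proofs are in the appendix.

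\section{bias-aware inference and placebo cutoffs}
\label{sec:setup}

\subsection{preliminaries}

Let $(x_i,y_i(0),y_i(1))$, $i=1,\dots,n$, be i.i.d.\ with law $P$. At a cutoff $c\in(0,1)$ we observe $x_i$ and $y_i$, where $y_i=y_i(1)$ if $x_i\ge c$ and $y_i=y_i(0)$ otherwise. The law of the sample is $\PP_c$. Let $g_+(x),\sigma_+^2(x)$ be the mean and variance of $y_i(1)$ given $x_i=x$, and define $g_-(x),\sigma^2_-(x)$ in the same way for $y_i(0)$. The parameter of interest is $\tau(c)$, where $\tau:=g_+-g_-$. We fix $\alpha\in(0,1/2)$.

For $s>0$, let $\ell(s):=\lceil s\rceil-1$ and define, on a given interval,
\[
[g]_s:=\sup_{x\ne x'}\frac{|g^{(\ell(s))}(x)-g^{(\ell(s))}(x')|}{|x-x'|^{s-\ell(s)}},\qquad
\|g\|_{C^s}:=[g]_s+\sum_{j=0}^{\ell(s)}\|g^{(j)}\|_\infty .
\]
For example, $[g]_2\le M$ means that $|g''|\le M$ almost everywhere. We write $C^s$ for the functions on $[0,1]$ with finite norm.

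\begin{assumption}\label{as:main}
For some $\gamma>1/4$ and $C_0<\infty$, the following hold on $[0,1]$: (i)~$x_i$ has a density $f$ with $1/C_0\le f\le C_0$; (ii)~$\sigma_\pm^2\ge1/C_0$ and $\E[y_i(d)^4|x_i=x]\le C_0$ for $d=0,1$; (iii)~$\|\tau\|_{C^\gamma}\le C_0$.
\end{assumption}

Let $\mathcal P(\gamma,C_0)$ be the class of these laws. The baseline $g_-$ can be any bounded measurable function. The support of $x_i$ may be larger than $[0,1]$, in which case the other observations are ignored. The procedure uses $\gamma$ but not $C_0$. The next assumption is needed only to describe the length, and the procedure does not use its constants.

\begin{assumption}\label{as:smooth}
The functions $f$ and $\sigma_\pm^2$ are continuous at $c$, and $[g_\pm]_s\le M_\pm<\infty$ on a neighborhood of $c$.
\end{assumption}

Let $\chi(B,v)$ be the $1-\alpha$ quantile of $|\mathcal N(B,v^2)|$. A Gaussian estimator with standard deviation $v$ and absolute bias at most $B$ yields a valid interval of half-length $\chi(B,v)$. Let $\mathcal K_s$ be the set of $w\in L^2[0,1]$ with $\int w=1$ and $\int u^jw(u)du=0$ for $1\le j\le\ell(s)$. The worst-case bias of such a kernel is
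\[
\mathsf b_s(w):=\sup\Big\{\Big|\int_0^1w(u)g(u)du-g(0)\Big|:[g]_s\le1\Big\}.
\]
Consider the estimator with equivalent kernels $w_\pm$ on the two sides of the cutoff and bandwidth $tn^{-1/(2s+1)}$. Multiplying the half-length of its bias-aware interval by $n^{s/(2s+1)}$, taking the limit, and optimizing gives
\begin{equation}\label{eq:oracle}
\chi_s^*:=\inf_{w_\pm\in\mathcal K_s,\ t>0}\chi\bigg(t^s\sum_\pm M_\pm\mathsf b_s(w_\pm),\ \Big(\frac1{tf(c)}\sum_\pm\sigma_\pm^2(c)\|w_\pm\|_2^2\Big)^{1/2}\bigg).
\end{equation}
This is our benchmark. It is the half-length constant of the intervals of Armstrong and Koles\'ar (2018, 2020) for the class in Assumption~\ref{as:smooth}, with $s$ and $M_\pm$ known. The infimum includes different bandwidths on the two sides, since a kernel may vanish on part of $[0,1]$.

\subsection{a growth lemma}

The method rests on the fact that a bounded function is rarely much larger than the average of its own preceding values. The following lemma, similar in spirit to Borel's growth lemma (see Hayman, 1964), requires no regularity.

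\begin{lemma}\label{lem:growth}
Let $z:\RR\to[0,Z]$ be measurable, let $1\le G\le N$ be integers, and let $d,\Lambda,\zeta>0$ with $Nd\le1$. The set of $c\in[0,1]$ at which
\begin{equation}\label{eq:growth}
z(c)>\Lambda\Big(\zeta+\frac1N\sum_{i=G}^Nz(c-id)\Big)
\end{equation}
has Lebesgue measure at most $2(G/N+2/\Lambda)\{1+\log_2(1+Z/\zeta)\}$. The same holds with $c+id$ in place of $c-id$.
\end{lemma}

To see how it is used, let $b(t)$ be the bias that an estimator would have if the cutoff were $t$, and take $z=b^q$ with $q$ even. Outside a set of measure roughly $1/\Lambda$, the bias at $c$ is then at most about $\Lambda^{1/q}$ times its $L^q$ average over placebo cutoffs on one side of $c$. We let $\Lambda$ grow fast enough for the Borel--Cantelli lemma to apply, and let $q$ grow fast enough that $\Lambda^{1/q}\to1$. The first choice gives coverage almost everywhere, and the second gives the oracle constant.

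The bias itself cannot be estimated, because it involves the value of a regression function at a point. We therefore write it as a telescoping sum of differences between smoothers, whose powers can be estimated without bias. What remains at the finest scale is the difference of two smoothing errors, one for $g_+$ and one for $g_-$. If the same smoother is used for both, this difference depends on $\tau$ alone. This is why the baseline can be arbitrary.

\section{adaptive inference at almost every cutoff}
\label{sec:main}

\subsection{the placebo interval}
\label{sec:constr}

All tuning sequences depend on $n$ only through $L:=\lfloor\log_2n\rfloor$. With $\bar n:=2^L$, set
\begin{gather*}
\Lambda:=2^{L^{1/4}},\qquad R:=2^{\lceil L^{1/2}\rceil},\qquad k:=2\lceil L^{1/3}\rceil,\qquad \Delta:=R/\bar n,\\
a_*:=\bar n^{-2/(4\gamma+1)},\qquad \epsilon_n:=a_*^\gamma,\qquad \hmax:=\bar n^{-1/(4\gamma+1)}/R .
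\end{gather*}

\medskip\noindent\textsc{bins.} Partition $[0,1)$ into bins $I_j=[(j-1)\Delta,j\Delta)$. Let $m_j$, $\bar y_j$, and $S_j^2$ be the number, mean, and unbiased sample variance of the outcomes in $I_j$. Deal the observations of each bin cyclically, in the order of their indices, into $k$ groups. Let $\hat\mu$ be the step function equal to $\bar y_j$ on $I_j$, and let $\hat\mu_r$ be the corresponding step function of the means in group $r$. For functions $D$ and $\varphi$, write
\[
D[\varphi](t):=\int D(x)\varphi(t+x)dx .
\]

\medskip\noindent\textsc{candidates.} Let $\mathscr W$ be a fixed enumeration of the polynomials on $[0,1]$ that have rational coefficients and integrate to one. A candidate is a triple $(w_+,w_-,h)$. Each $w_\pm$ is among the first $L$ members of $\mathscr W$ and satisfies $\|w_\pm\|_\infty\le L$, and $h=2^{-i/L}\hmax\ge R\Delta$ for an integer $i\ge0$. With $W_\pm(x):=h^{-1}w_\pm((\pm x-\Delta)/h)$, the candidate's estimator and variance estimator are
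\begin{equation}\label{eq:est}
\hat\tau:=W_+[\hat\mu](c)-W_-[\hat\mu](c)=\sum_j\omega_j\bar y_j,\qquad \hat v^2:=\sum_j\omega_j^2S_j^2/m_j,
\end{equation}
where $\omega_j:=\int_{I_j}(W_+-W_-)(x-c)dx$. The shift by $\Delta$ gives zero weight to the bin containing $c$.

\medskip\noindent\textsc{bias bound.} Fix a bounded function $K$ on $[-1,1]$ with $\int K=1$ and $\int u^jK(u)du=0$ for $1\le j<2\gamma$, and put $K_a(x):=a^{-1}K(x/a)$. For a given candidate, let $a_l:=2^{-l}h/R$, and let $J$ be the first $l\ge0$ with $a_l\le a_*$. On each side $\pm$ we use the following \emph{contrasts} $D$. Each comes with a radius $a$ such that $D$ vanishes outside $[-a,a]$, an even exponent $q$, and a floor $\rho$:
\begin{align}
\text{leading:}\quad&D=W_\pm-K_{a_0},&&(a,q,\rho)=\big(2h,\ k,\ (\bar nh)^{-1/2}/L\big);\label{eq:lead}\\
\text{fine:}\quad&D=D_l:=K_{a_l}-K_{a_{l+1}},\ \ 0\le l<J,&&(a,q,\rho)=\big(a_l,\ 2,\ \epsilon_nR^{1/4}\big).\label{eq:fine}
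\end{align}
For each contrast, let $N:=\lfloor1/(4a\Lambda)\rfloor$ and $G:=\lceil N/\Lambda\rceil$. The placebo cutoffs are $t_i:=c\pm4ai$ for $G\le i\le N$. Define
\begin{equation}\label{eq:Ahat}
\hat A_\pm(D):=\frac1N\sum_{i=G}^N\prod_{r=1}^qD[\hat\mu_r](t_i),\qquad
\hat B_\pm(D):=\big(2\Lambda\max\{\hat A_\pm(D)+\rho^q,0\}\big)^{1/q}.
\end{equation}
The groups are independent, so each product is unbiased for the $q$-th power of the population contrast, whatever the error distribution. Unbiased estimates of powers are also the basis of the $L^q$ norm estimators of Lepski, Nemirovski, and Spokoiny (1999). The candidate's bias bound is
\begin{equation}\label{eq:Bhat}
\hat B:=\sum_\pm\Big\{\hat B_\pm(W_\pm-K_{a_0})+\sum_{l<J}\hat B_\pm(D_l)\Big\}.
\end{equation}

\medskip\noindent\textsc{selection.} Let $\tilde\varsigma_\pm^2$ be the average of $n\Delta S_j^2/m_j$ over the bins contained in $c\pm[\Lambda^{-2},\Lambda^{-1}]$, and put $\tilde v^2:=(nh)^{-1}\sum_\pm\tilde\varsigma_\pm^2\|w_\pm\|_2^2$. Select the candidate that minimizes $\chi(\hat B,\tilde v)$, breaking ties in a fixed order, and report
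\begin{equation}\label{eq:CI}
\CI:=\big[\hat\tau\pm\chi(\hat B,\hat v)\big].
\end{equation}
If $c\notin(3/\Lambda,1-3/\Lambda)$, or if any of the quantities above is undefined, set $\CI:=\RR$.

\subsection{theory}

Let $\mu_\pm$ be the step function equal to $\E[g_\pm(x_i)|x_i\in I_j]$ on $I_j$. The population value of a candidate estimator is $\theta:=W_+[\mu_+](c)-W_-[\mu_-](c)$. We first show that $\hat B$ does bound the bias.

\begin{lemma}\label{lem:bias}
There is a constant $C$ such that, for each $P\in\mathcal P(\gamma,C_0)$, there are nonrandom sets $E_L(P)\subset[0,1]$ of Lebesgue measure
\begin{equation}\label{eq:measure}
|E_L(P)|\le CL^52^{-L^{1/4}}
\end{equation}
with the following property. With probability tending to one, uniformly in $P$ and in $c\notin E_L(P)$, all candidates satisfy $|\theta-\tau(c)|\le\hat B+C\epsilon_n$.
\end{lemma}

The remainder $\epsilon_n$ is negligible relative to the standard error of every candidate. Moreover, the selection uses only outcomes that are too far from the cutoff to enter $\hat\tau$, so it does not distort the Gaussian approximation. This leads to the coverage result.

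\begin{theorem}\label{th:cover}
Let $\CI$ be defined by \eqref{eq:CI} with $\gamma>1/4$.
\begin{itemize}
\item[(i)] For every $P$ satisfying Assumption~\ref{as:main}, and for Lebesgue-almost every $c\in(0,1)$,
\[
\liminf_{n\to\infty}\PP_c(\tau(c)\in\CI)\ge1-\alpha .
\]
\item[(ii)] For every $C_0$, with the sets of Lemma~\ref{lem:bias},
\[
\liminf_{n\to\infty}\ \inf_{P\in\mathcal P(\gamma,C_0)}\ \inf_{c\notin E_L(P)}\PP_c(\tau(c)\in\CI)\ge1-\alpha .
\]
\item[(iii)] For every $C_0$ and every probability density $\pi$ on $[0,1]$,
\[
\liminf_{n\to\infty}\ \inf_{P\in\mathcal P(\gamma,C_0)}\int\PP_c(\tau(c)\in\CI)\,\pi(c)dc\ge1-\alpha .
\]
\end{itemize}
\end{theorem}

Part (i) is the usual pointwise asymptotic guarantee, with the cutoff held fixed. Part (iii) says that the interval is uniformly valid when the cutoff is drawn, independently of the sample, from any density. The density does not have to be known.

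\subsection{improved inference}

Our main result shows that the interval is as short as the benchmark \eqref{eq:oracle}. There is no exceptional set in this statement.

\begin{theorem}\label{th:length}
Let $c\in(0,1)$, and let Assumptions~\ref{as:main} and~\ref{as:smooth} hold.
\begin{itemize}
\item[(i)] If $0<s<2\gamma$, then $\tfrac12|\CI|\le(\chi_s^*+\op(1))\,n^{-s/(2s+1)}$.
\item[(ii)] If $s\ge2\gamma$, then $|\CI|=\Op(R^{1/2}n^{-2\gamma/(4\gamma+1)})$, where $R=n^{o(1)}$.
\end{itemize}
\end{theorem}

The interval does not depend on $(s,M_+,M_-)$, so the bound holds for every triple that the DGP satisfies. In particular, the constants need only be valid on an arbitrarily small neighborhood of the cutoff. The comparison with bias correction is now immediate.

\begin{corollary}\label{cor:rbc}
Let Assumption~\ref{as:main} hold with $\gamma=2$. Suppose that Assumptions~2.2 and~4.1 of Cavaliere et al.\ (2025) hold at $c$ with $p=1$, so that $g_\pm''$ are H\"older near $c$ with some exponent $\eta\in(0,1]$ and their bandwidth satisfies $nh^5=O(1)$. Then the length of $\CI$, divided by that of the \textsf{RBC} or \textsf{mPLP} interval, is $\Op(n^{-\eta/(25+10\eta)})$.
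\end{corollary}

A researcher who does not wish to give up the classical guarantee can have both guarantees, at the classical rate, by restricting the candidates.

\begin{corollary}\label{cor:both}
Let $p\ge1$ be an integer and $\gamma>(p+1)/2$. Keep only the candidates with $w_\pm\in\mathcal K_{p+2}$ and $h\le\bar n^{-1/(2p+3)}$. Then Theorem~\ref{th:cover} continues to hold. In addition, under Assumption~\ref{as:main}, at every $c$ at which Assumption~\ref{as:smooth} holds with some $s>p+1$, the asymptotic coverage is at least $1-\alpha$ and $|\CI|=\Op(n^{-(p+1)/(2p+3)})$.
\end{corollary}

The method also applies to the value $g(c)$ of a regression function. In this case we observe $y_i=y_i(1)$ for all $i$, write $g=g_+$, and omit all terms with a minus subscript. The kernels are defined on $[-1,1]$, with $W_+(x):=h^{-1}w_+(x/h)$. The definitions of $\mathcal K_s$, $\mathsf b_s$, and $\chi^*_s$ are changed accordingly.

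\begin{corollary}\label{cor:curve}
With these changes, and with $\tau$ replaced by $g$, Theorems~\ref{th:cover} and~\ref{th:length} hold for nonparametric regression.
\end{corollary}

\section{limits to adaptation}
\label{sec:limits}

It suffices to prove lower bounds in a submodel. Let $x_i$ be uniform on $[0,1]$. Given $x_i$, let $y_i(0)\sim\mathcal N(0,1)$ and $y_i(1)\sim\mathcal N(g(x_i),1)$, so that $\tau=g$. Denote the law of the sample by $\PP_{g,c}$. Let $\mathcal I_n$ be any interval that is a measurable function of the sample and $c$. We call it \emph{valid at $(g,c)$} if $\liminf_n\PP_{g,c}(g(c)\in\mathcal I_n)\ge1-\alpha$. No uniformity is required.

\begin{theorem}\label{th:lower}
Let $\gamma>1/4$.
\begin{itemize}
\item[(i)] Fix $c\in(0,1)$, and suppose $\mathcal I_n$ is valid at $(g,c)$ for every $g\in C^\gamma$. Then there is an infinitely differentiable $g$ for which $|\mathcal I_n|$ is not $\op(n^{-\gamma/(2\gamma+1)})$ at $c$.
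\item[(ii)] Suppose that, for every $g\in C^\gamma$, $\mathcal I_n$ is valid at $(g,c)$ for almost every $c$. Then there is an infinitely differentiable $g$ for which $|\mathcal I_n|$ is not $\op(n^{-2\gamma/(4\gamma+1)})$ on a set of cutoffs of positive measure.
\item[(iii)] Under the hypothesis of (ii), for every $s\ge\gamma$ and every positive sequence $\delta_n\to0$, there is a $g\in C^s$ for which $|\mathcal I_n|$ is not $\Op(\delta_nn^{-s/(2s+1)})$ on a set of cutoffs of positive measure.
\end{itemize}
\end{theorem}

By part (i), no interval with the length in Theorem~\ref{th:length} can be valid at every cutoff. Part (ii) shows that adaptation must stop at $s=2\gamma$. Part (iii) shows that, for $\gamma\le s<2\gamma$, the rate in Theorem~\ref{th:length} is optimal even among intervals that are allowed a null set. These bounds concern rates. We do not claim that $\chi^*_s$ is the smallest constant attainable by such intervals.

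The proof uses a Baire category argument to obtain local uniformity, followed by standard testing bounds (Low, 1997; Ingster and Suslina, 2003). Part (ii) is the counterpart of a result of Bull and Nickl (2013) for $L^2$ confidence sets.

\section{guidance for applied researchers}
\label{sec:guide}

\noindent\textsc{what is assumed about the cutoff.} The law of the running variable and the potential outcomes is held fixed as the cutoff varies. Jumps and kinks caused by the treatment are allowed, because they belong to $\tau$. The guarantee is silent if the cutoff was placed at an isolated irregularity of the baseline, or if another policy changes at the same threshold. It does not address sorting around the cutoff.

\medskip\noindent\textsc{choice of $\gamma$.} This is the only substantive input. The choice $\gamma=2$ is implied by the usual local linear assumptions and gives oracle length for all $s<4$. A Lipschitz effect, $\gamma=1$, already gives length $n^{-2/5+o(1)}$ when the regression functions have two bounded derivatives.

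\medskip\noindent\textsc{sample size.} The interval is explicit and involves no resampling. However, the sequences $\Lambda$, $R$, and $k$ were chosen to keep the proofs short, and the approximations converge slowly. We have not run simulations and make no claim about performance at typical sample sizes.

\section{conclusions}
\label{sec:concl}

The impossibility of adaptive inference in RDD depends on requiring coverage at every cutoff. At almost every cutoff, placebo estimates bound the bias as tightly as prior knowledge of a H\"older class would. This holds with no smoothness assumption on the baseline, and for all orders of smoothness below twice the order assumed for the treatment effect. The main open problem is to calibrate the bias bound for moderate samples, where a bootstrap approximation to the placebo statistics may help. Fuzzy designs and multivariate running variables are also left for future work.

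\appendix
\section*{APPENDIX}

\section{notation}

Kernels and step functions are extended by zero outside their domains. The letter $C$ denotes a constant that may change between occurrences and depends only on $\gamma$, $C_0$, and $K$. In the proofs of Theorem~\ref{th:length} and the corollaries it may also depend on $P$, $c$, $s$, and a fixed pair of kernels, and in the proof of Theorem~\ref{th:lower} it depends on $s$ and a fixed bump function. Inequalities are asserted for all sufficiently large $n$. We repeatedly use that, for all fixed $b,\delta>0$,
\begin{equation}\label{eq:orders}
L^b=o(\Lambda),\qquad\Lambda^b=o(R^\delta),\qquad R^{bk}=o(\bar n^\delta),\qquad(3\Lambda)^{1/k}\to1 .
\end{equation}
Since $\gamma>1/4$, we have $\Delta\le a_*$ and $\Delta^{\gamma\wedge1}\le\epsilon_n$. Every candidate satisfies
\begin{equation}\label{eq:hrange}
\bar nh\ge R^2,\qquad(\bar nh)^{-1/2}\ge\epsilon_nR^{1/2},
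\end{equation}
with equality in the second relation at $h=\hmax$. There are at most $L^2+1$ bandwidths, and $J\le L$. Hence at most $CL^3$ contrasts are used in total, counting the two sides separately.

\section{preliminaries}

\subsection{critical values}

The function $\chi$ is continuous, homogeneous of degree one, and nondecreasing in $B\ge0$. Since $\alpha<1/2$, we have $\chi(B,v)\ge B$. For $t\ge B$, the probability
\[
\PP(|\mathcal N(B,v^2)|\le t)=\Phi((t-B)/v)+\Phi((t+B)/v)-1
\]
is nonincreasing in $v$, so $\chi$ is also nondecreasing in $v$. In particular,
\begin{equation}\label{eq:chi}
\chi(B,\lambda v)\le\chi(\lambda B,\lambda v)=\lambda\chi(B,v)\qquad\text{for }\lambda\ge1 .
\end{equation}

\subsection{bins and conditioning}
\label{app:bins}

Throughout, $c\in(3/\Lambda,1-3/\Lambda)$. Let $\mathscr B$ be the $\sigma$-field that records the bin, if any, of each observation. Given $\mathscr B$, the outcomes are independent. Those in a bin $I_j$ to the right (left) of $c$ have the law of $y_i(1)$ ($y_i(0)$) given $x_i\in I_j$. Their mean is the value of $\mu_+$ ($\mu_-$) on $I_j$, their variance $s_j^2$ lies in $[1/C,C]$, and their fourth moment is at most $C_0$.

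Let $p_j:=\PP(x_i\in I_j)$, and let $\Omega_0$ be the event that $|m_j/(np_j)-1|\le1/L$ for all $j$. Since $np_j\ge R/C_0$, Chernoff's inequality gives
\[
\PP_c(\Omega_0^c)\le2\bar n\exp\{-R/(3C_0L^2)\}\to0 .
\]
On $\Omega_0$, each bin has between $R/C$ and $CR$ observations, and each group has at least $R/(Ck)$.

Every contrast has $\Delta\le a\le2\hmax$. Its placebo windows $[t_i-a,t_i+a]$ are at least $2a$ apart, so no bin meets two of them. Their distance from $c$ is at least $4aG-a\ge\Lambda^{-2}/2$, and they lie within $2/\Lambda$ of $c$. Call a bin \emph{inner} if it meets $[c-2\hmax,c+2\hmax]$. Since $\hmax=o(\Lambda^{-2})$, the quantities $\hat B$ and $\tilde v$ use no inner bin, whereas $\hat\tau$ and $\hat v$ use only inner bins.

Let $\mathscr G$ be generated by $\mathscr B$ and the outcomes in the bins that are not inner. The selected candidate and its $\hat B$ are $\mathscr G$-measurable. The law of the inner outcomes given $\mathscr G$ is the same as their law given $\mathscr B$.

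\subsection{placebo moments}

For a contrast $D$ on side $\pm$, let
\[
b(t):=D[\mu_\pm](t),\qquad A(c):=\frac1N\sum_{i=G}^Nb(c\pm4ai)^q .
\]
Let $\Omega\in\mathscr G$ be the event that $\Omega_0$ holds and that $|\hat A_\pm(D)-A(c)|\le(A(c)+\rho^q)/2$ for all contrasts.

\begin{lemma}\label{lem:conc}
Uniformly in $P\in\mathcal P(\gamma,C_0)$ and $c$, $\PP_c(\Omega)\to1$. On $\Omega$, every contrast satisfies
\begin{equation}\label{eq:sandwich}
\big(\Lambda(A(c)+\rho^q)\big)^{1/q}\le\hat B_\pm(D)\le(3\Lambda)^{1/q}\Big(\max_{G\le i\le N}|b(t_i)|+\rho\Big).
\end{equation}
\end{lemma}

\noindent\textsc{proof.} On $\Omega$, the quantity $\hat A_\pm(D)+\rho^q$ is between $1/2$ and $3/2$ times $A(c)+\rho^q$. This gives \eqref{eq:sandwich}.

To bound the probability, condition on $\mathscr B$ and work on $\Omega_0$. The variables $D[\hat\mu_r](t_i)$ are independent across both $r$ and $i$, with means $b_i:=b(t_i)$. By the Cauchy--Schwarz inequality in each bin, their variances are at most
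\[
\frac{Ck}R\sum_j\Big(\int_{I_j}D(x-t_i)dx\Big)^2\le\frac{Ck\|D\|_2^2}{\bar n}=:V .
\]
The $i$-th product in \eqref{eq:Ahat} therefore has mean $b_i^q$ and variance at most $(b_i^2+V)^q-b_i^{2q}$. If $b_i^2\ge qV\Lambda$, this is at most $b_i^{2q}(e^{1/\Lambda}-1)\le2b_i^{2q}/\Lambda$. Otherwise it is at most $(2qV\Lambda)^q$. As $q$ is even, $\sum_ib_i^{2q}\le(\sum_ib_i^q)^2$, and so
\[
\var[\hat A_\pm(D)|\mathscr B]\le2A(c)^2/\Lambda+(2qV\Lambda)^q/N .
\]
By Chebyshev's inequality, the conditional probability that this contrast violates the definition of $\Omega$ is at most
\begin{equation}\label{eq:cheb}
\frac8\Lambda+\frac4N\Big(\frac{2qV\Lambda}{\rho^2}\Big)^q .
\end{equation}

For a leading contrast, $\|D\|_2^2\le CR/h$, so $2qV\Lambda/\rho^2\le Ck^2L^2\Lambda R\le R^2$. Also $N\ge\bar n^{1/(4\gamma+1)}$. By \eqref{eq:orders}, the second term in \eqref{eq:cheb} is at most $1/\Lambda$.

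For a fine contrast, $\|D\|_2^2\le C/a$, $1/N\le8a\Lambda$, and $a>a_*$. The second term is then at most
\[
\frac{Ck^2\Lambda^3}{\bar n^2a_*\epsilon_n^4R}=\frac{Ck^2\Lambda^3}R\le\frac1\Lambda,
\]
because $\bar n^2a_*\epsilon_n^4=\bar n^2a_*^{4\gamma+1}=1$. A union bound over the contrasts gives $\PP_c(\Omega_0\setminus\Omega)\le CL^3/\Lambda\to0$. \hfill$\square$

\subsection{gaussian approximation}

\begin{lemma}\label{lem:clt}
For the selected candidate, let $v^2:=\sum_j\omega_j^2s_j^2/m_j$. On $\Omega_0$, we have $v\ge(nh)^{-1/2}/C$ and
\[
\sup_u\Big|\PP_c\Big(\frac{\hat\tau-\theta}v\le u\,\Big|\,\mathscr G\Big)-\Phi(u)\Big|\le\frac{CL}R,\qquad
\PP_c\Big(\Big|\frac{\hat v}v-1\Big|>\frac1L\,\Big|\,\mathscr G\Big)\le\frac{CL^4}{R^2}.
\]
\end{lemma}

\noindent\textsc{proof.} The weights $\omega_j$ to the right of $c$ sum to one, and at most $3h/\Delta$ of them are nonzero. Hence $\sum_j\omega_j^2\ge\Delta/(3h)$, which gives the lower bound on $v$. Since $|\omega_j|\le L\Delta/h$, the largest weight on a single observation satisfies
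\[
\bar\omega:=\max_j|\omega_j|/m_j\le CL/(nh),
\]
and so $\bar\omega/v\le CL/R$ by \eqref{eq:hrange}. Given $\mathscr G$, $\hat\tau$ is a weighted sum of independent outcomes with mean $\theta$ and variance $v^2$. The Berry--Esseen theorem bounds the error of the normal approximation by $C\bar\omega/v$. Finally, $\hat v^2$ has conditional mean $v^2$ and conditional variance at most $C\sum_j\omega_j^4/m_j^3\le C\bar\omega^2v^2$. Chebyshev's inequality and $|\hat v/v-1|\le|\hat v^2/v^2-1|$ give the last claim. \hfill$\square$

\section{proofs of main results}

\subsection{proofs from section~\ref{sec:setup}}

\subsubsection*{proof of lemma~\ref{lem:growth}}

Cover $[0,1]$ by consecutive blocks of length $Nd$, whose total length is at most $2$. Fix a block starting at $t_0$, fix $u\in[0,d)$, and put $z_i:=z(t_0+u+(i-1)d)$ for $1\le i\le N$. Let
\[
T_i:=N\zeta+\sum_{1\le j\le i}z_j,
\]
with an empty sum if $i\le0$. Call $i$ bad if the $i$-th point satisfies \eqref{eq:growth}. The sum in \eqref{eq:growth} includes $z_1,\dots,z_{i-G}$, so a bad index has $z_i>\Lambda T_{i-G}/N$.

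Group the indices according to the integer $l$ for which $2^lN\zeta\le T_{i-G}<2^{l+1}N\zeta$. There are at most $1+\log_2(1+Z/\zeta)$ groups. Let $i^*$ be the largest index in group $l$. Each bad index $i\le i^*-G$ in this group contributes more than $\Lambda2^l\zeta$ to $T_{i^*-G}$, which is less than $2^{l+1}N\zeta$. There are therefore at most $2N/\Lambda$ such indices, and the group has at most $G$ indices above $i^*-G$.

The fraction of bad indices is thus at most $(G/N+2/\Lambda)\{1+\log_2(1+Z/\zeta)\}$. Integrating over $u$ and summing over the blocks proves the first claim. The second follows by reflection. \hfill$\square$

\subsection{proofs from section~\ref{sec:main}}

\subsubsection*{proof of lemma~\ref{lem:bias}}

Let $E_L(P)$ consist of $[0,3/\Lambda]\cup[1-3/\Lambda,1]$ and all $c$ at which
\[
b(c)^q>\Lambda(A(c)+\rho^q)
\]
for some contrast. The functions $\mu_\pm$ and the list of contrasts do not depend on the cutoff, and they depend on $n$ only through $L$. Apply Lemma~\ref{lem:growth} with $z=b^q$, $d=4a$, and $\zeta=\rho^q$. We have $|b|\le CL$, $\rho\ge1/\bar n$, and $q\le k$, so $1+\log_2(1+Z/\zeta)\le CL^2$. Also $G/N\le2/\Lambda$. Each contrast therefore contributes measure at most $CL^2/\Lambda$, which proves \eqref{eq:measure}.

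Now let $c\notin E_L(P)$. On $\Omega$, the lower bound in \eqref{eq:sandwich} gives $|D[\mu_\pm](c)|\le\hat B_\pm(D)$ for all contrasts. By telescoping,
\[
\theta-\tau(c)=\sum_\pm\pm\Big\{(W_\pm-K_{a_0})[\mu_\pm](c)+\sum_{l<J}D_l[\mu_\pm](c)\Big\}
+\Big\{K_{a_J}[\mu_+-\mu_-](c)-\tau(c)\Big\}.
\]
The sum over $\pm$ is at most $\hat B$ in absolute value. In the last term, $\mu_+-\mu_-$ is a weighted average of $\tau$ over each bin, so it differs from $\tau$ by at most $C\Delta^{\gamma\wedge1}$. By Taylor's theorem and the moment conditions on $K$, $|K_{a_J}[\tau](c)-\tau(c)|\le Ca_J^\gamma\le C\epsilon_n$. Hence the last term is at most $C\epsilon_n$ in absolute value. The conclusion holds on $\Omega$, and Lemma~\ref{lem:conc} applies. \hfill$\square$

\subsubsection*{proof of theorem~\ref{th:cover}}

\noindent\textsc{part}~(ii). All $o(1)$ terms below are uniform in $P$ and $c\notin E_L(P)$. Condition on $\mathscr G$ and work on $\Omega$. By the preceding proof, $\theta-\tau(c)=\beta+\beta'$ with $|\beta|\le\hat B$ and $|\beta'|\le C\epsilon_n$. By Lemma~\ref{lem:clt} and \eqref{eq:hrange}, $|\beta'|/v\le CR^{-1/2}$.

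Put $v':=(1-1/L)v$. Lemma~\ref{lem:clt} and the monotonicity of $\chi$ in its second argument give
\begin{align*}
\PP_c(\tau(c)\in\CI|\mathscr G)
&\ge\PP_c\big(|\hat\tau-\tau(c)|\le\chi(\hat B,v')\,\big|\,\mathscr G\big)-o(1)\\
&\ge\PP\big(|\mathcal N(\beta+\beta',v^2)|\le\chi(\hat B,v')\big)-o(1),
\end{align*}
where $\mathscr G$-measurable quantities are held fixed in the last probability. The total variation distance between $\mathcal N(\beta+\beta',v^2)$ and $\mathcal N(\beta,v'^2)$ is $o(1)$. Under the latter law the probability is at least $1-\alpha$, because $|\beta|\le\hat B$. Since $\PP_c(\Omega)\to1$, part (ii) follows.

\medskip\noindent\textsc{part}~(i). The bound \eqref{eq:measure} is summable in $L$. By the Borel--Cantelli lemma, almost every $c$ belongs to only finitely many of the sets $E_L(P)$. Part (ii) applies at each such $c$.

\medskip\noindent\textsc{part}~(iii). By \eqref{eq:measure} and the absolute continuity of the integral, $\sup_P\int_{E_L(P)}\pi\to0$. Now apply part (ii). \hfill$\square$

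\subsubsection*{proof of theorem~\ref{th:length}}

\noindent\textsc{step 1: variances.} Under Assumption~\ref{as:smooth}, $f$, $\sigma_\pm^2$, and $g_\pm$ are continuous at $c$. Hence, on $\Omega_0$,
\[
n\Delta s_j^2/m_j\to\varsigma_\pm^2:=\sigma_\pm^2(c)/f(c)
\]
uniformly over the bins on side $\pm$ within $2/\Lambda$ of $c$. Given $\mathscr B$, $S_j^2$ has mean $s_j^2$ and variance at most $C/R$, so $\tilde\varsigma_\pm^2=\varsigma_\pm^2+\op(1)$. By the Cauchy--Schwarz inequality, the sum of $\omega_j^2$ over side $\pm$ is at most $\Delta\|w_\pm\|_2^2/h$.

Together with Lemma~\ref{lem:clt}, these facts show that the selected candidate has $\hat v\le(1+\op(1))\tilde v$. By \eqref{eq:chi},
\begin{equation}\label{eq:min}
\tfrac12|\CI|\le(1+\op(1))\min\chi(\hat B,\tilde v),
\end{equation}
where the minimum is over all candidates. It remains to exhibit one good candidate.

\medskip\noindent\textsc{step 2: bias bounds.} Let $s\le2\gamma$, and fix $w_\pm\in\mathscr W\cap\mathcal K_s$. These kernels are available for all large $n$. Near $c$, the functions $g_\pm$ are H\"older of order $s\wedge1$. Replacing $\mu_\pm$ by $g_\pm$ and removing the shift by $\Delta$ therefore costs at most $C\Delta^{s\wedge1}$. The function $u\mapsto g_\pm(t\pm hu)$ has seminorm at most $M_\pm h^s$. Thus, for $|t-c|\le2/\Lambda$ and $a\le\hmax$,
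\begin{align*}
|W_\pm[\mu_\pm](t)-g_\pm(t)|&\le M_\pm h^s\mathsf b_s(w_\pm)+C\Delta^{s\wedge1},\\
|K_a[\mu_\pm](t)-g_\pm(t)|&\le C(a^s+\Delta^{s\wedge1}).
\end{align*}
Insert these bounds into the upper bound in \eqref{eq:sandwich}, and use $J\le L$. On $\Omega$, for every candidate bandwidth,
\begin{equation}\label{eq:Bupper}
\hat B\le(3\Lambda)^{1/k}\Big\{h^s\sum_\pm M_\pm\mathsf b_s(w_\pm)+\frac2{L\sqrt{\bar nh}}\Big\}
+CL\Lambda^{1/2}\big\{(h/R)^s+\Delta^{s\wedge1}+\epsilon_nR^{1/4}\big\}.
\end{equation}

\medskip\noindent\textsc{step 3: proof of part (i).} We first check that $\mathscr W\cap\mathcal K_s$ is dense in $\mathcal K_s$ in the $L^2$ norm. Expand $w\in\mathcal K_s$ in shifted Legendre polynomials, which have integer coefficients. Membership of $\mathcal K_s$ says exactly that the coefficient of degree $j$ equals $(-1)^j(2j+1)$ for $j\le\ell(s)$. The remaining coefficients can be truncated and approximated by rationals, which proves density. Also, subtracting a Taylor polynomial from $g$ in the definition of $\mathsf b_s$ shows that $|\mathsf b_s(w)-\mathsf b_s(w')|\le\|w-w'\|_2$ on $\mathcal K_s$.

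Given $\delta>0$, we can therefore choose $w_\pm\in\mathscr W\cap\mathcal K_s$ and $t>0$ at which the objective in \eqref{eq:oracle} is at most $\chi_s^*+\delta$. Since $0<s<2\gamma$ and the ratio of adjacent bandwidths tends to one, there are candidate bandwidths with $h=(t+o(1))n^{-1/(2s+1)}$.

Put $r_n:=n^{-s/(2s+1)}$. Both $\Delta^{s\wedge1}$ and $\epsilon_n$ are smaller than $r_n$ by a power of $n$. By \eqref{eq:orders}, \eqref{eq:Bupper}, and Step 1,
\[
\frac{\hat B}{r_n}\le t^s\sum_\pm M_\pm\mathsf b_s(w_\pm)+\op(1),\qquad
\frac{\tilde v^2}{r_n^2}=\frac1t\sum_\pm\varsigma_\pm^2\|w_\pm\|_2^2+\op(1).
\]
By \eqref{eq:min} and the monotonicity, homogeneity, and continuity of $\chi$, we obtain $|\CI|/2\le(\chi_s^*+\delta+\op(1))r_n$. Since $\delta$ is arbitrary, part (i) follows.

\medskip\noindent\textsc{step 4: proof of part (ii).} Assumption~\ref{as:smooth} also holds with $s=2\gamma$ and some finite constants. Take fixed $w_\pm\in\mathscr W\cap\mathcal K_{2\gamma}$ and $h=\hmax$. Then $h^{2\gamma}\le\epsilon_n$ and $\Delta^{(2\gamma)\wedge1}\le\epsilon_n$. By \eqref{eq:hrange} and \eqref{eq:Bupper}, both $\hat B$ and $\tilde v$ are $\Op(\epsilon_nR^{1/2})$. The result follows from \eqref{eq:min}. \hfill$\square$

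\subsubsection*{proof of corollary~\ref{cor:rbc}}

Theorem~\ref{th:length}(i) with $s=2+\eta$ gives $|\CI|=\Op(n^{-(2+\eta)/(5+2\eta)})$. The lengths of the \textsf{RBC} and \textsf{mPLP} intervals, multiplied by $(nh)^{1/2}$, converge in probability to positive constants (Cavaliere et al., 2025, Section~4.3). Their bandwidths satisfy $(nh)^{1/2}=O(n^{2/5})$. Finally, $(2+\eta)/(5+2\eta)-2/5=\eta/(25+10\eta)$. \hfill$\square$

\subsubsection*{proof of corollary~\ref{cor:both}}

The proof of Theorem~\ref{th:cover} applies to any nonrandom, nonempty subset of the candidates. For the remaining claims we may assume $p+1<s\le\min\{p+2,2\gamma\}$, so that $\mathcal K_s=\mathcal K_{p+2}$. Taylor's theorem gives, uniformly over the retained candidates,
\[
|\theta-\tau(c)|\le CL(h^s+\Delta)=o((nh)^{-1/2}).
\]
The proof of Theorem~\ref{th:cover}(ii) then applies with $\beta=0$, whether or not $c\in E_L(P)$. Since $\gamma>(p+1)/2$, the largest retained bandwidth is of order $n^{-1/(2p+3)}$. Using it in \eqref{eq:min} and \eqref{eq:Bupper} gives the length. \hfill$\square$

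\subsubsection*{proof of corollary~\ref{cor:curve}}

Delete all terms with a minus subscript from the proofs above. The leading contrast still vanishes outside $[-2h,2h]$, and the estimator still uses only inner bins. The bin containing $c$ needs no special treatment, because no treatment status changes there. The last term of the telescoping identity becomes $K_{a_J}[\mu_+](c)-g(c)$, which is at most $C\epsilon_n$ in absolute value because $g\in C^\gamma$. In Lemma~\ref{lem:clt}, at most $4h/\Delta$ weights are nonzero. In Step~3, use the Legendre polynomials on $[-1,1]$, for which the constrained coefficients are again rational. The other steps change only in their constants. \hfill$\square$

\subsection{proofs from section~\ref{sec:limits}}

\subsubsection*{proof of theorem~\ref{th:lower}}

We may take $\mathcal I_n$ to be closed. Set $\varepsilon:=(1-2\alpha)/7$, and put $s:=\gamma$ in parts (i) and (ii). Let $\nu$ be the point mass at $c$ in part (i), and Lebesgue measure on $[0,1]$ otherwise. Write $\bar\PP_g$ for the joint law of $c\sim\nu$ and a sample from $\PP_{g,c}$. The set $F:=\{g:\|g\|_{C^s}\le1\}$ is complete in the supremum metric. The infinitely differentiable functions with $\|g\|_{C^s}<1$ are dense in it, as is seen by dilating, mollifying, and shrinking.

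\medskip\noindent\textsc{local uniformity.} For fixed $n$, the map $g\mapsto\bar\PP_g$ is continuous in total variation. Since $\mathcal I_n$ is closed, $g\mapsto\bar\PP_g(g(c)\in\mathcal I_n)$ is upper semicontinuous. The sets
\[
F_m:=\{g\in F:\ \bar\PP_g(g(c)\in\mathcal I_n)\ge1-\alpha-\varepsilon\text{ for all }n\ge m\}
\]
are therefore closed. By the hypothesis and Fatou's lemma, they cover $F$.

In part (iii) we argue by contradiction. Suppose that, for every $g\in C^s$, $|\mathcal I_n|=\Op(\delta_nn^{-s/(2s+1)})$ at almost every $c$. Add to the definition of $F_m$ the condition
\begin{equation}\label{eq:short}
\bar\PP_g\big(|\mathcal I_n|\ge\delta_n^{1/2}n^{-s/(2s+1)}\big)\le\varepsilon\qquad\text{for all }n\ge m .
\end{equation}
The sets remain closed, and they still cover $F$ by dominated convergence.

In all three parts, Baire's theorem shows that some $F_m$ contains a relative neighborhood of an infinitely differentiable $g_0$ with $\|g_0\|_{C^s}<1$.

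Let $\phi:\RR\to[0,1]$ be infinitely differentiable, supported in $(0,1)$, and equal to one on $[\varepsilon,1-\varepsilon]$. For $1/h$ an integer and $\xi\in\{-1,1\}^{1/h}$, let
\[
\psi_\xi(x):=\kappa h^s\sum_j\xi_j\phi(x/h-j+1).
\]
Then $\|\psi_\xi\|_{C^s}\le C\kappa$ and $\|\psi_\xi\|_\infty\le\kappa h^s$. For a sufficiently small fixed $\kappa\in(0,\varepsilon]$ and all small $h$, every $g_\xi:=g_0+\psi_\xi$ belongs to $F_m$. So does $g_0$ plus any single translated bump of this size.

\medskip\noindent\textsc{part}~(i). Let $h:=n^{-1/(2\gamma+1)}$ and $g_1(x):=g_0(x)+\kappa h^\gamma\phi(1/2+(x-c)/h)$. The Kullback--Leibler divergence between the two samples is at most $n\kappa^2h^{2\gamma+1}/2=\kappa^2/2$. By Pinsker's inequality, their total variation distance is at most $\varepsilon$. Under $g_0$, the interval therefore contains both $g_0(c)$ and $g_1(c)$ with probability at least $1-2\alpha-3\varepsilon>0$, for all large $n$. These two values differ by $\kappa n^{-\gamma/(2\gamma+1)}$.

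\medskip\noindent\textsc{part}~(ii). Let $1/h:=\lceil n^{2/(4\gamma+1)}\rceil$, and let $\mathbb Q_c$ be the uniform mixture of $\PP_{g_\xi,c}$ over $\xi$. With $\xi,\xi'$ independent and uniform, the second moment of $d\mathbb Q_c/d\PP_{g_0,c}$ under $\PP_{g_0,c}$ is
\[
\E_{\xi,\xi'}\Big(1+\int_c^1(e^{\psi_\xi\psi_{\xi'}}-1)dx\Big)^n .
\]
On the $j$-th cell, the integrand equals $\xi_j\xi_j'\sinh u+\cosh u-1$, where $u=\psi_\xi^2\le\kappa^2h^{2\gamma}$ does not depend on $\xi$. The integral is thus at most $\sum_j\xi_j\xi_j'u_j+\kappa^4h^{4\gamma}$, for nonrandom $u_j\in[0,2\kappa^2h^{2\gamma+1}]$. Using $1+x\le e^x$ and $\cosh x\le e^{x^2/2}$, the second moment is at most
\[
\exp\big(2\kappa^4n^2h^{4\gamma+1}+\kappa^4nh^{4\gamma}\big)\le e^{3\kappa^4},
\]
where we used $\gamma>1/4$. Hence the total variation distance between $\mathbb Q_c$ and $\PP_{g_0,c}$ is at most $\frac12(e^{3\kappa^4}-1)^{1/2}\le\varepsilon$, for every $c$.

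The number $|\psi_\xi(c)|$ does not depend on $\xi$, and it equals $\kappa h^\gamma$ on a set of cutoffs of measure at least $1-2\varepsilon$. Under each $\bar\PP_{g_\xi}$, the interval contains one of the two points $g_0(c)\pm|\psi_\xi(c)|$ with probability at least $1-\alpha-\varepsilon$. Under $\bar\PP_{g_0}$, it therefore does so with probability at least $1-\alpha-2\varepsilon$. It also contains $g_0(c)$ with probability at least $1-\alpha-\varepsilon$. For all large $n$, we obtain
\[
\bar\PP_{g_0}(|\mathcal I_n|\ge\kappa h^\gamma)\ge1-2\alpha-5\varepsilon=2\varepsilon .
\]
Since $h^\gamma$ is of order $n^{-2\gamma/(4\gamma+1)}$, dominated convergence gives the claim with $g=g_0$.

\medskip\noindent\textsc{part}~(iii). Let $1/h:=\lceil n^{1/(2s+1)}\rceil$. Draw $\xi$ uniformly and $c\sim\nu$, and let $\xi^c$ be $\xi$ with the sign of the cell containing $c$ reversed. The pairs $(\xi,c)$ and $(\xi^c,c)$ have the same law. The Kullback--Leibler divergence between $\PP_{g_\xi,c}$ and $\PP_{g_{\xi^c},c}$ is at most $2\kappa^2nh^{2s+1}\le2\kappa^2$, so their total variation distance is at most $\varepsilon$.

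When the sample is drawn from $\PP_{g_\xi,c}$, the interval therefore contains both $g_\xi(c)$ and $g_{\xi^c}(c)$ with overall probability at least $1-2\alpha-3\varepsilon$. These values differ by $2\kappa h^s$ outside a set of cutoffs of measure at most $2\varepsilon$. Hence, for each large $n$, some $g_\xi\in F_m$ satisfies $\bar\PP_{g_\xi}(|\mathcal I_n|\ge2\kappa h^s)\ge2\varepsilon$. This contradicts \eqref{eq:short}, because $\delta_n\to0$. \hfill$\square$

\section*{References}

\begin{description}
\item \textsc{Armstrong, T.B.}\ (2021): Adaptation bounds for confidence bands under self-similarity. \emph{Bernoulli} 27, 1348--1370.
\item \textsc{Armstrong, T.B., and Koles\'ar, M.}\ (2018): Optimal inference in a class of regression models. \emph{Econometrica} 86, 655--683.
\item \textsc{Armstrong, T.B., and Koles\'ar, M.}\ (2020): Simple and honest confidence intervals in nonparametric regression. \emph{Quantitative Economics} 11, 1--39.
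\item \textsc{Aronow, P.M., and Lopatto, P.}\ (2026): Adaptive confidence sets for binary regression without design smoothness. arXiv:2608.01309.
\item \textsc{Bull, A.D., and Nickl, R.}\ (2013): Adaptive confidence sets in $L^2$. \emph{Probability Theory and Related Fields} 156, 889--919.
\item \textsc{Cai, T.T., and Low, M.G.}\ (2004): An adaptation theory for nonparametric confidence intervals. \emph{Annals of Statistics} 32, 1805--1840.
\item \textsc{Cai, T.T., Low, M., and Ma, Z.}\ (2014): Adaptive confidence bands for nonparametric regression functions. \emph{Journal of the American Statistical Association} 109, 1054--1070.
\item \textsc{Calonico, S., Cattaneo, M.D., and Farrell, M.H.}\ (2018): On the effect of bias estimation on coverage accuracy in nonparametric inference. \emph{Journal of the American Statistical Association} 113, 767--779.
\item \textsc{Calonico, S., Cattaneo, M.D., and Titiunik, R.}\ (2014): Robust nonparametric confidence intervals for regression-discontinuity designs. \emph{Econometrica} 82, 2295--2326.
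\item \textsc{Cavaliere, G., Gon\c{c}alves, S., Nielsen, M.\O., and Zanelli, E.}\ (2025): Improved inference for nonparametric regression and regression-discontinuity designs. arXiv:2512.00566, version of March 3, 2026.
\item \textsc{Donoho, D.L.}\ (1994): Statistical estimation and optimal recovery. \emph{Annals of Statistics} 22, 238--270.
\item \textsc{Ganong, P., and J\"ager, S.}\ (2018): A permutation test for the regression kink design. \emph{Journal of the American Statistical Association} 113, 494--504.
\item \textsc{Ghosh, A., Imbens, G., and Wager, S.}\ (2025): PLRD: Partially linear regression discontinuity inference. arXiv:2503.09907.
\item \textsc{Gin\'e, E., and Nickl, R.}\ (2010): Confidence bands in density estimation. \emph{Annals of Statistics} 38, 1122--1170.
\item \textsc{Hall, P., and Horowitz, J.}\ (2013): A simple bootstrap method for constructing nonparametric confidence bands for functions. \emph{Annals of Statistics} 41, 1892--1921.
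\item \textsc{Hayman, W.K.}\ (1964): \emph{Meromorphic Functions}. Clarendon Press.
\item \textsc{Imbens, G.W., and Lemieux, T.}\ (2008): Regression discontinuity designs: A guide to practice. \emph{Journal of Econometrics} 142, 615--635.
\item \textsc{Ingster, Y.I., and Suslina, I.A.}\ (2003): \emph{Nonparametric Goodness-of-Fit Testing Under Gaussian Models}. Springer.
\item \textsc{Juditsky, A., and Lambert-Lacroix, S.}\ (2003): Nonparametric confidence set estimation. \emph{Mathematical Methods of Statistics} 12, 410--428.
\item \textsc{Kettlewell, N., and Siminski, P.}\ (2022): Optimal model selection in RDD and related settings using placebo zones. arXiv:2212.04043.
\item \textsc{Lepski, O., Nemirovski, A., and Spokoiny, V.}\ (1999): On estimation of the $L_r$ norm of a regression function. \emph{Probability Theory and Related Fields} 113, 221--253.
\item \textsc{Low, M.G.}\ (1997): On nonparametric confidence intervals. \emph{Annals of Statistics} 25, 2547--2554.
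\item \textsc{Picard, D., and Tribouley, K.}\ (2000): Adaptive confidence interval for pointwise curve estimation. \emph{Annals of Statistics} 28, 298--335.
\item \textsc{Robins, J., and van der Vaart, A.}\ (2006): Adaptive nonparametric confidence sets. \emph{Annals of Statistics} 34, 229--253.
\end{description}

\end{document}
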